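\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theor}{Theorem}
\newtheorem*{theore}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{defi}{Definition}
\newtheorem{conj}{Conjecture}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\NN}{\mathbb N}
\newcommand{\proj}{\mathbf P}
\newcommand{\Ga}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\Om}{\Omega}
\newcommand{\Si}{\Sigma}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cY}{\mathcal Y}
\newcommand{\op}{\mathrm{op}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\sm}{\smallsetminus}

\title{Acyclic K\"ahler groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

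\begin{document}
\setcounter{tocdepth}{1}
\maketitle
\tableofcontents

\section{Introduction and results}

\subsection{The main result}
A group is called K\"ahler (resp.\ projective) if it is the fundamental group of a compact K\"ahler manifold (resp.\ of a smooth complex projective variety). Hodge theory strongly constrains the first cohomology of such a group \cite{abckt}. In degree two the manifold carries its K\"ahler class, and one may hope that an infinite fundamental group keeps some trace of it (cf.\ \cite{ko,kl}):

\begin{conj}[Carlson--Toledo]\label{conj}
Every infinite K\"ahler group has a subgroup of finite index with $b_2>0$.
\end{conj}

Reznikov \cite{re} proved this for groups without property (T). Klingler, Koziarz and Maubon \cite{kkm} proved it in the presence of certain variations of Hodge structure. Klingler \cite{kl} then allowed other degrees, and showed that $b_2+b_4>0$ for every K\"ahler group with an unbounded complex linear representation. The underlying question is whether an infinite K\"ahler group must virtually have any cohomology at all. We show that it need not.

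\begin{theor}\label{main}
There is a smooth complex projective surface whose fundamental group $\Ga$ is infinite, has no proper subgroup of finite index, and is acyclic:
$$H_i(\Ga,\ZZ)=0\quad\text{for all } i>0.$$
Moreover $\Ga$ can be chosen to contain any given finitely presented group.
\end{theor}

A few remarks put this in context.
\begin{itemize}
\item Conjecture~\ref{conj} fails, and so does its analogue in every positive degree. Finite-dimensional twisted coefficients do not help, since by Malcev's theorem every finite-dimensional representation of $\Ga$ is trivial. In particular the hypothesis of Klingler's theorem cannot be weakened to ``infinite''.
\item Hu and Wu \cite{hw} recently constructed infinite projective groups without finite quotients. They prove that their groups have $b_2>0$.
\item Every finitely presented group embeds in a finitely presented acyclic group \cite{bdm}. Theorem~\ref{main} says that the latter can be taken projective.
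\item Our groups have property (T) by \cite{ej}, as Reznikov's theorem requires. They are far from linear, and we say nothing about the conjecture on cocompact lattices discussed in \cite{kl}.
\end{itemize}

\subsection{Ingredients for the proof}
The group $\Ga$ is the group of units of a ring. Throughout, $k=\mathbb F_3$, and algebras are associative unital $k$-algebras. The Leavitt algebra $L$ is generated by $s_0,s_1,s_0^*,s_1^*$ subject to
\begin{equation}\label{leavitt}
s_i^*s_j=\delta_{ij},\qquad s_0s_0^*+s_1s_1^*=1.
\end{equation}

\begin{defi}
An \emph{infinite sum algebra} \cite{wa} is an algebra $C$ with elements $a_0,a_1,a_0^*,a_1^*$ satisfying \eqref{leavitt} and an endomorphism $c\mapsto c^\infty$ such that
\begin{equation}\label{sum}
c^\infty=a_0\,c\,a_0^*+a_1\,c^\infty a_1^*.
\end{equation}
We call an algebra \emph{absorbing} if it is isomorphic to $L\otimes C$ for a non-zero infinite sum algebra $C$.
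\end{defi}

\begin{theor}\label{acyclic}
If $R$ is absorbing, then $R^\times$ is infinite, acyclic and without proper subgroups of finite index.
\end{theor}

The main step is to realize such groups geometrically. For a group $\pi$ let $\pm\pi\subset k[\pi]^\times$ be the group $\{\pm1\}\times\pi$. For a subgroup $H\subset\pm\pi$ let $I_H$ be the span of the elements $h-1$, $h\in H$. A bar denotes the involution $g\mapsto g^{-1}$ of $k[\pi]$.

\begin{defi}
Let $Y$ be a smooth connected projective variety and $\pi=\pi_1(Y)$. A \emph{curve subgroup} of $\pm\pi$ is the image of a map $(\epsilon,f_*):\pi_1(Z)\to\pm\pi$. Here $Z$ is a connected projective nodal curve with smooth components, $f:Z\to Y$ is a morphism and $\epsilon:\pi_1(Z)\to\{\pm1\}$ is a character.
\end{defi}

\begin{theor}\label{real}
Suppose that $b_1(Y)=0$. Let $H_1,\dots,H_r$ be curve subgroups and
$$\La=k[\pi]/(I_{H_1}^2,\dots,I_{H_r}^2).$$
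Suppose that $\La$ has a central idempotent $\eps$ with $\bar\eps=1-\eps$ such that $R=\eps\La$ is absorbing. Then $R^\times$ is the fundamental group of a smooth projective surface.
\end{theor}

Here $R^\times$ appears as the monodromy group of a family of branched double covers of curves mapping to $Y$, acting on homology with coefficients in $\La$. The point is that, up to a finite group, the kernel of the monodromy is generated by loops around degenerations, and such loops can be filled in.

For a suitable $Y$, the group $\pi$ has a non-elementary hyperbolic quotient in which \emph{every} finitely generated subgroup is the image of a curve subgroup. The last ingredient is then purely algebraic.

\begin{theor}\label{quot}
Let $\pi$ be a finitely generated group with a non-elementary hyperbolic quotient $Q$, and let $\Ga_0$ be a finitely presented group. There are an absorbing algebra $R$ with $\Ga_0\subset R^\times$ and a morphism $\rho:\pi\to Q\to R^\times$ with the following property. The map
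$$k[\pi]\longrightarrow R\times R^\op,\qquad g\longmapsto(\rho(g),\rho(g)^{-1})$$
is onto, and its kernel is generated by finitely many $I_H^2$ with $H\subset\pm\pi$ finitely generated.
\end{theor}

Several of the ideas have earlier sources.
\begin{itemize}
\item Theorem~\ref{acyclic} combines Wagoner's swindle \cite{wa} with a homological stability argument. The closest results are the acyclicity of Thompson's group $V$ \cite{sw} and of the units of the Leavitt algebra over $\mathbb F_2$ \cite{kh}.
\item K\"ahler groups were obtained by killing powers of Dehn twists in \cite{af,ef}. The choice of characteristic $3$ is suggested by Assion's presentation of $Sp_{2g}(\mathbb F_3)$ as a quotient of a braid group \cite{as}.
\item Reducible curves with infinite monodromy whose components have finite monodromy come from the approach of Bogomolov and Katzarkov to the Shafarevich conjecture \cite{bk}.
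\item The first step in the proof of proposition~\ref{cocycle} follows the construction of wreath-like products in \cite{cios}.
\end{itemize}

\subsection{Organization of the paper}
Sections~\ref{s:abs} and \ref{s:hyp} prove theorems~\ref{acyclic} and \ref{quot}. Section~\ref{s:lasso} is a computation in a surface group, and section~\ref{s:pencil} contains two geometric lemmas. Both are used in section~\ref{s:mono} to prove theorem~\ref{real}. Theorem~\ref{main} is deduced in section~\ref{s:end}.

\section{Absorbing algebras: proof of theorem~\ref{acyclic}}\label{s:abs}

The algebra $L$ is infinite and simple, with centre $k$. It is spanned by the elements $s_\mu s_\nu^*$, where $\mu,\nu$ are binary words \cite{aas}. The tensor product of an absorbing algebra with a non-zero algebra is again absorbing. In this section $R$ is absorbing and modules are left modules. By \eqref{leavitt}, $R^m\simeq R$ for all $m\geq1$, so $GL_m(R)\simeq R^\times$. We write $EL_m$ for the group generated by the elementary matrices $x_{ij}(r)$.

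\subsection{The complex of frames}
A \emph{frame} is a pair $(x,y)\in R^2$ with $xy=1$. A family of $m$ frames is \emph{admissible} if $x_iy_j=0$ for $i\ne j$ and its complement $N=R(1-\sum y_ix_i)$ is of the form $R\oplus N'$. In that case
$$R\simeq R^{m+1}\oplus N'\simeq R\oplus N'=N.$$
So $R^\times$ acts transitively on admissible families of length $m$, with stabilizers isomorphic to $R^\times$.

Let $\cY_r$ be the following simplicial complex. Its vertices are the admissible frames equipped with a colour in $\{1,\dots,r\}$. Its simplices are the admissible families with distinct colours. One simplex is a strict fundamental domain for $R^\times$.

\begin{lemma}\label{conn}
The complex $\cY_r$ is $(r-2)$-connected.
\end{lemma}

\begin{proof}
We use induction on $r$; the complex $\cY_1$ is non-empty. Let $f:K\to\cY_r$ be the inclusion of a finite subcomplex of dimension $\le r-2$. We modify $f$ one vertex at a time.

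Suppose that $f(z)=v$ and that $v'$ has the colour of $v$. Suppose that $f$ maps the link of $z$ into a subcomplex $\mathcal L\simeq\cY_{r-1}$ contained in the links of both $v$ and $v'$. Then replacing $f(z)$ by $v'$ does not change the homotopy class of $f$, since $\{v,v'\}*\mathcal L$ is $(r-2)$-connected.

Let $\alpha=0\cdots0$ and $\beta=1\cdots1$ be longer than all words occurring in the vertices $(x,y)$ of $K$. Then $s_\alpha^*xs_\beta=s_\beta^*ys_\alpha=0$. First replace each $v=(x,y)$ by $(s_\alpha^*x,ys_\alpha)$, taking for $\mathcal L$ the link of $v$. Now every simplex of $f(K)$ stays admissible when we add the frame $u=(s_{\beta0}^*,s_{\beta0})$, because $(s_{\beta1}^*,s_{\beta1})$ lies in the complement. Next replace each vertex $v$ of colour $r$ by $u$, taking for $\mathcal L$ the complex built on the complement of $\{v,u\}$. The resulting map has image in the star of $u$.
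\end{proof}

\begin{prop}\label{units}
\begin{itemize}
\item[(a)] The group $R^\times$ is acyclic.
\item[(b)] Let $M=M_1\oplus\dots\oplus M_4$, with each $M_i$ free of finite non-zero rank. Let $G_i\subset GL(M)$ be the subgroup fixing $M_i$ pointwise and preserving the sum of the other summands. Then $GL(M)$ is the amalgam of $G_1,G_2,G_3$ along their pairwise intersections.
\item[(c)] $GL_m(R)=EL_m(R)$ for $m\ge4$.
\item[(d)] $R^\times$ is infinite and has no proper subgroup of finite index.
\item[(e)] If $R$ is simple with centre $k$, every proper normal subgroup of $R^\times$ lies in $\{\pm1\}$.
\end{itemize}
\end{prop}

\begin{proof}
(a) Put $G=R^\times$. An isomorphism $R\oplus R\simeq R$ gives an embedding $g\mapsto g\oplus1$ of $G$ in itself. These embeddings are all conjugate, and a composite of two of them is again of this kind. So they all induce one idempotent $j$ on homology.

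Let $q>0$ and assume that $H_i(G)=0$ for $0<i<q$. In the spectral sequence for the action on $\cY_{q+2}$, the rows $0<i<q$ vanish and the bottom row computes the homology of a simplex. Hence $H_q(G)$ is generated by the images of the vertex stabilizers. So $j$ is onto on $H_q(G)$, and is therefore the identity. By K\"unneth, $H_q(G\times G)=H_q(G)^2$. Thus \eqref{sum} gives $\infty_*=\mathrm{id}+\infty_*$ on $H_q(G)$, and $H_q(G)=0$.

(b) This expresses that $\cY_3$ is simply connected \cite[II.12]{bh}.

(c) As $\cY_2$ is connected, $GL_m$ is generated by two coordinate copies of $GL_{m-1}$ for $m\geq 3$. So it is generated by coordinate copies of $GL_2$. These are perfect by (a), and $[GL_2,GL_2]\subset EL_4$ by Whitehead's lemma.

(d) The group $x_{12}(L)$ is infinite. So a normal subgroup of finite index of $EL_4(R)$ contains some $x_{12}(r)$ with $0\neq r\in L$. It then contains all the $x_{ij}(RrR)$, and $RrR=R$.

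(e) Let $g\in GL_4(R)$, $g\neq\pm1$. Put $e_\alpha=s_\alpha s_\alpha^*$. For each $m$, the matrices $t=x_{ij}(e_\alpha re_\beta)$ with $|\alpha|=|\beta|=m$ generate $GL_4(R)$. So one of them has $h=[g,t]\ne1$.

The matrices $gs_\alpha$ and $s_\beta^*g^{-1}$ involve only $O(1)$ words, all of length $m+O(1)$. For large $m$ some word $\gamma$ is incomparable with these and with $\alpha,\beta$. Then $e_\gamma$ annihilates $t-1$ and $g(t-1)g^{-1}$ on both sides. Hence $h=\mathrm{diag}(h_1,1,1,1)$ in a suitable basis. The normal closure of $g$ contains $[h,x_{12}(1)]=x_{12}(h_1-1)$, and we conclude as in (d).
\end{proof}

Parts (a) and (d) are theorem~\ref{acyclic}.

\subsection{A supply of infinite sum algebras}

\begin{lemma}\label{model}
Let $\Ga_0$ be a finitely generated group. There is a finitely generated infinite sum algebra $C$, simple with centre $k$, with $\Ga_0\subset C^\times$. It is the direct limit of a sequence of surjections between finitely presented infinite sum algebras $C_\nu$.
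\end{lemma}

\begin{proof}
Consider the vector space whose basis is the set of infinite words $\xi$ in the alphabet $\NN$. For a finite word $u$ let $\lambda_u(\xi)=u\xi$. Let $\lambda_u^*$ delete the prefix $u$ and kill the words without it. Put $a_0=\lambda_0$ and $a_0^*=\lambda_0^*$. Let $a_1$ raise the first letter by one, and let $a_1^*$ lower it, killing the words $0\xi$. For an operator $c$ put $c^\infty(n\xi)=\lambda_n c(\xi)$. Then \eqref{leavitt} and \eqref{sum} hold.

Let $w$ merge the first two letters by means of a bijection $\NN^2\to\NN$. Then
\begin{equation}\label{merge}
c^{\infty\infty}=w^{-1}c^\infty w.
\end{equation}
Let $\Ga_0$ permute the first letter faithfully. Let $S$ consist of the $a_i$, the $a_i^*$, $w^{\pm1}$ and a finite symmetric generating set of $\Ga_0$. The algebra $C$ generated by $S\cup S^\infty$ is stable under $\infty$ by \eqref{merge}. It contains all $\lambda_u$ and $\lambda_u^*$.

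Let $0\neq c\in C$. For some long word $u$, the operator $c\lambda_u$ is a non-zero finite sum $\sum c_v\lambda_v$ with $c_v\in k$. If the letter $n$ occurs in none of these words, then $\lambda_{vn}^*c\lambda_{un}=c_v$. So $C$ is simple. If $c$ is central, then $c=\lambda_{un}^*c\lambda_{un}\in k$.

Lift $\infty$ to the free algebra on the generators. Let $\mathcal R$ be a finite set of relations of $C$ which includes \eqref{leavitt}, the invertibility of $w$, and \eqref{sum} and \eqref{merge} for the generators. Modulo $\mathcal R$, both sides of \eqref{sum} and of \eqref{merge} are algebra morphisms in $c$, so these identities hold for every $c$. The ideal generated by $\mathcal R\cup\mathcal R^\infty$ is therefore stable under $\infty$. Letting $\mathcal R$ grow gives the $C_\nu$.
\end{proof}

\section{Quotients of hyperbolic groups: proof of theorem~\ref{quot}}\label{s:hyp}

\subsection{Dehn filling}
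We use the following result twice. Part (i) combines \cite[theor.~7.11]{bo} with \cite[theor.~1.1, cor.~1.2]{os}, and part (ii) is proved in \cite{su}.

\begin{theore}[Bowditch, Osin, Sun]
Let $E_0,\dots,E_m$ be an almost malnormal family of quasi-convex subgroups of a hyperbolic group $Q$. There is a finite set $\mathcal F\subset Q\sm\{1\}$ with the following property. If the subgroups $N_i\lhd E_i$ avoid $\mathcal F$, and $K$ is their normal closure in $Q$, then:
\begin{itemize}
\item[(i)] each $E_i/N_i$ injects in $Q/K$, and $Q/K$ is hyperbolic if all the $E_i/N_i$ are;
\item[(ii)] $K$ is the free product of the groups $tN_it^{-1}$, $0\le i\le m$, where $t$ runs through a suitable set of representatives of $Q/E_iK$.
\end{itemize}
\end{theore}

\subsection{Cocycles with finitely many values}
For groups $G$ and $\Om$, let $G(\Om)$ be the group of maps $\Om\to G$ taking finitely many values. The group $\Om$ acts on it by right translation. For $E\subset\Om$, let $G_E\simeq G$ be the subgroup of maps that are constant on $E$ and trivial elsewhere.

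\begin{prop}\label{cocycle}
Let $Q$ be a non-elementary hyperbolic group and $G$ a finitely generated perfect group. There are a quotient $\Om$ of $Q$, a lift $\rho:Q\to G(\Om)\rtimes\Om$ of the quotient map, and a subset $\cA\subset\Om$, such that $\rho(Q)\supset G_\cA$ and finitely many right translates of $\cA$ cover $\Om$.
\end{prop}

\begin{proof}
\emph{Step 1: the quotient.} Let $b_1,\dots,b_m$ generate $G$. We may assume that $Q$ has no non-trivial finite normal subgroup. Then it contains a malnormal family of infinite cyclic subgroups $\langle g_0\rangle,\dots,\langle g_m\rangle$ \cite{ol}, \cite[\S 6.2]{dgo}. Apply Dehn filling with $N_0=1$ and $N_i=\langle g_i^{p_i}\rangle$, for distinct large primes $p_i$. The group $\Om=Q/K$ is infinite and hyperbolic.

After conjugating the $g_i$, we may assume that $1$ belongs to each set of representatives in (ii). Let $\theta:K\to G$ send $g_i^{p_i}$ to $b_i$ and the other free generators to $1$. Then $\theta(qg_i^{p_i}q^{-1})=1$ unless $q\in K\langle g_i\rangle$. Hence:
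\begin{itemize}
\item[(a)] for each $h\in K$, we have $\theta(qhq^{-1})=1$ for all $q$ outside finitely many cosets of $K$.
\end{itemize}
Let $K_0=\langle g_1^{p_1},\dots,g_m^{p_m}\rangle$. An element $q\notin K$ lies in at most one $K\langle g_i\rangle$, so $\theta(qK_0q^{-1})$ is cyclic. As $G$ is perfect, we can find elements $h_1,\dots,h_m\in[K_0,K_0]$ such that:
\begin{itemize}
\item[(b)] $\theta(h_i)=b_i$, and $\theta(qh_iq^{-1})=1$ for $q\notin K$.
\end{itemize}

\emph{Step 2: a labelling for each vertex.} Fix a finite presentation of $Q$, the corresponding Cayley graph of $\Om$, and a geodesic spanning tree rooted at $1$. Write $|x|=d(1,x)$, let $x_t$ be the ancestor of $x$ at level $t$, and let $(x|y)$ be the Gromov product at $1$. Choose an integer $\delta\ge1$ such that
$$(x|z)\ge\min\{(x|y),(y|z)\}-\delta,\qquad d(x_t,y_t)\le\delta\ \text{ for } t\le(x|y).$$
Let $\ell\geq2\delta+3$ bound the lengths of the relators and of words for the $h_i$.

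A \emph{labelling} assigns elements of $G$ to oriented edges, opposite edges getting inverse elements. The \emph{holonomy} of a path is the product of its labels. For a vertex $a$, define a labelling $u_a$ as follows. Go from $a$ to $x$ in the tree, cross the edge $xy$, and return to $a$ in the tree. Then $u_a(xy)$ is the image under $\theta$ of the word read.

A closed path at $x$ reading $h$ has holonomy $\theta(qhq^{-1})$, where $q$ is read along the tree from $a$ to $x$. By (a) there is an integer $r_0$, independent of $a$, such that:
\begin{itemize}
\item[(c)] $u_a$ has trivial holonomy on every closed path of length $\le3\delta\ell$ through a point at distance $\ge r_0$ from $a$.
\end{itemize}
For $t\le(x|y)$, the rungs $[x_i,y_i]$ cut the closed path $1\to x_t\to y_t\to1$ into closed paths of length $\le\ell$, each meeting $[1,x_t]$. This has two consequences.
\begin{itemize}
\item[(d)] If $u_a(xy)\ne1$, then $[1,x]$ passes within $r_0$ of $a$. Hence $(x|a)\ge|a|-r_0$.
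\item[(e)] For fixed $d$, the labels $u_a(xy)$ with $|a|>r_0$ and $|x|\le|a|+d$ lie in a finite set independent of $a$.
\end{itemize}
For (e), suppose that the label is non-trivial and put $t=|a|-r_0-1$. By (c) and (d), we may replace the tree path from $a$ to $x$ by $a\to a_t\to x_t\to x$ without changing the holonomy. The same holds for $y$. This leaves a closed path at $a$ of bounded length.

\emph{Step 3: shadows.} Put $r=r_0+4\delta+\ell$ and $\kappa=10r$. For $j\ge1$, let $\cA_j$ be a maximal $\kappa$-separated subset of the sphere $|x|=j\kappa$. Every vertex is within $2\kappa$ of $\cA=\bigcup\cA_j$, so finitely many right translates of $\cA$ cover $\Om$. Put
$$C_a=\{x:(x|a)\ge|a|-r\},\qquad O_j=\bigcup_{i\ge j}\bigcup_{a\in\cA_i}C_a.$$
The sets $C_a$, $a\in\cA_j$, are pairwise disjoint. We claim that any two vertices joined by a path in $O_j$ satisfy
\begin{equation}\label{shadow}
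(x|y)\ge j\kappa-r-2\delta.
\end{equation}
We may truncate the unions at some level and argue by descending induction on $j$. Two successive visits $x\in C_a$ and $x'\in C_{a'}$ of the path, with $a,a'\in\cA_j$, are adjacent or separated by a path in $O_{j+1}$. In both cases $(x|x')\ge j\kappa-r-1$. Thus $d(a,a')\le2(r+1+2\delta)<\kappa$, and $a=a'$. So either the path lies in $O_{j+1}$, or it visits a single $C_a$. In the second case all its vertices $y$ satisfy $(y|a)\ge j\kappa-r-\delta$. This proves \eqref{shadow}.

\emph{Step 4: separating the supports.} Fix $j$ and put $t=j\kappa+\kappa/2$. Choose a vertex $o$ in each component of $O_{j+1}$. Define
$$\psi(x)=\begin{cases}x&\text{if }|x|\le t,\\ o_t&\text{if $x$ is in the component of $O_{j+1}$ containing $o$},\\ x_t&\text{otherwise.}\end{cases}$$
By \eqref{shadow}, $d(\psi x,x_t)\le\delta$ whenever $|x|\geq t$. Extend $\psi$ to edges: by the identity inside the ball $|x|\le t$, and by geodesics, of length $\le3\delta$, elsewhere. For $a\in\cA_j$ let $z_a=\psi^*u_a$. These labellings have the following properties.
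\begin{itemize}
\item Their labels lie in one finite set, by (e).
\item $z_a$ is trivial on the edges inside $O_{j+1}$.
\item $z_a$ and $u_a$ have the same holonomy on closed paths of length $\le\ell$. Indeed, either the path lies in the ball, or (c) applies both to it and to its image.
\item If $z_a(xy)\ne1$, then $(x|a)\ge|a|-r_0-4\delta$ by (d). So the ball of radius $\ell$ about $x$ lies in $C_a$.
\end{itemize}
By the second and fourth properties, a path of length $\le\ell$ meets the support of at most one $z_a$, $a\in\cA$.

\emph{Step 5: conclusion.} Let $z$ be the labelling equal to $z_a$ on the support of $z_a$, and trivial elsewhere. Let $z_q(x)$ be its holonomy along the path from $x$ reading $q$. This is trivial for relators, so $\rho(q)=(z_q,qK)$ defines a morphism $Q\to G(\Om)\rtimes\Om$. By (b), $z_{h_i}$ equals $b_i$ on $\cA$ and $1$ elsewhere.
\end{proof}

\begin{lemma}\label{const}
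Suppose in addition that every proper normal subgroup of $G$ is central. After conjugation by an element of $G(\Om)$, the group $\rho(Q)$ is generated by finitely many subgroups $G_E$, including $G_\Om$, and finitely many elements $(\zeta,\omega)$ in which $\zeta$ has central values.
\end{lemma}

\begin{proof}
Consider a group $\mathcal S$ generated by finitely many subgroups $c_iG_{E_i}c_i^{-1}$, where $c_i\in G(\Om)$ and the $E_i$ cover $\Om$. Write $x\sim y$ if $x$ and $y$ lie in the same sets $E_i$ and, for these $i$, the element $c_i(x)c_i(y)^{-1}$ is independent of $i$ modulo the centre. There are finitely many classes. On a class $E\subset E_i$, the group $\mathcal S$ restricts to $c_iG_Ec_i^{-1}$.

If $x\not\sim y$, evaluation at $x$ and $y$ maps $\mathcal S$ onto $G\times G$, by Goursat's lemma. A subgroup of a finite product of perfect groups which maps onto each pair of factors is the whole product. So $\mathcal S$ is the product of its restrictions to the classes.

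Apply this first to finitely many conjugates of $G_\cA$ in $\rho(Q)$ whose supports cover $\Om$. We find that $\rho(Q)$ contains a conjugate $cG_\Om c^{-1}$, and we may assume $c=1$.

Next let $\rho(s)=(z_s,\omega)$ for a generator $s$, and apply it to $G_\Om$ and $z_sG_\Om z_s^{-1}$. We find that $\rho(Q)\supset G_E$ for each level set $E$ of $z_s$ modulo the centre. So $\rho(s)$ is an element of $\prod G_E$ times an element $(\zeta,\omega)$ as required.
\end{proof}

\subsection{Quadratic relations}

\begin{lemma}\label{quad}
Let $\Theta$ be an algebra. In $k[EL_6(\Theta)]$ put $\xi_{ij}(a)=x_{ij}(a)-1$. The map $g\mapsto(g,g^{-1})$ identifies $M_6(\Theta)\times M_6(\Theta)^\op$ with the quotient of $k[EL_6(\Theta)]$ by the relations
$$[-\mathrm{Id}]=-1,\qquad \xi_{ij}(a)\xi_{lm}(b)=0\quad(j\ne l,\ i\ne m).$$
\end{lemma}

\begin{proof}
In the quotient each $\xi_{ij}$ is additive. For distinct indices the commutator relation becomes
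$$\xi_{im}(ab)=\xi_{ij}(a)\xi_{jm}(b)-\xi_{jm}(b)\xi_{ij}(a).$$
For distinct $i,j,l,m$ it gives
$$\xi_{ij}(a)\xi_{jm}(bc)=\xi_{ij}(a)\xi_{jl}(b)\xi_{lm}(c)=\xi_{il}(ab)\xi_{lm}(c).$$
So $\xi^+_{im}(ab)=\xi_{ij}(a)\xi_{jm}(b)$ depends only on $i$, $m$ and $ab$. Hence so does $\xi^-_{im}(ab)=\xi_{jm}(b)\xi_{ij}(a)$, and $\xi=\xi^+-\xi^-$.

Expand a product of two such elements using two new auxiliary indices, and look at the two middle factors. We find that every $\xi^+$ annihilates every $\xi^-$ on both sides, and that $\xi^+_{ij}\xi^+_{lm}=\xi^-_{lm}\xi^-_{ij}=0$ for $j\neq l$. Consequently, for distinct $i,j,m$,
$$\xi^+_{ij}(a)\xi^+_{jm}(b)=\xi^+_{im}(ab),\qquad \xi^-_{jm}(b)\xi^-_{ij}(a)=\xi^-_{im}(ab).$$
Use the same formulas to define $\xi^\pm_{ii}$; by associativity the choices do not matter. We obtain mutually annihilating images of $M_6(\Theta)$ and $M_6(\Theta)^\op$. So our algebra is a quotient of $k\times M_6(\Theta)\times M_6(\Theta)^\op$, where the group acts trivially on the factor $k$. The first relation kills this factor. Finally, the map of the statement sends $\xi^\pm_{ij}(a)$ to $(aE_{ij},0)$ and $(0,aE_{ij})$ respectively.
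\end{proof}

\subsection{Proof of theorem~\ref{quot}}
Take $C$ as in lemma~\ref{model}, and let $G=EL_6(L\otimes C)$. This group is finitely generated and perfect. By proposition~\ref{units}, its proper normal subgroups lie in $\{\pm1\}$. Apply lemma~\ref{const}.

Let $F$ be the free group on the resulting elements $(\zeta,\omega)$. It acts on $k^\Om$ by signed permutations. Let $\cD$ be the algebra of functions on $\Om$ generated by the $F$-translates of the characteristic functions of the sets $E$. The corresponding groups $G_E$ generate $EL_6(\cD\otimes L\otimes C)$. So $\rho(Q)$ is the quotient of
$$EL_6(\cD\otimes L\otimes C)\rtimes F$$
by relations of the form $w=\zeta\cdot\mathrm{Id}$, where $w\in F$ acts on $k^\Om$ as multiplication by a sign function $\zeta\in\cD$.

We now pass to finite presentations. Write $\cD$ as a direct limit of surjections of $F$-algebras $\cD_\nu$, not necessarily commutative, each given by finitely many $F$-orbits of generators and of relations. At stage $\nu$ keep finitely many of the relations $w=\zeta$, with $\zeta$ lifted so that $\zeta^2=1$, in such a way that each is eventually kept. Put
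$$Q_\nu=\bigl(EL_6(\cD_\nu\otimes L\otimes C_\nu)\rtimes F\bigr)/(w=\zeta\cdot \mathrm{Id}),\qquad A_\nu=(\cD_\nu\rtimes F)/(w-\zeta).$$
The groups $Q_\nu$ are finitely generated, the transition maps are onto, and the limit is $\rho(Q)$. Since $Q$ and $\Ga_0$ are finitely presented, for large $\nu$ the map $\rho$ lifts to a surjection $Q\to Q_\nu$, and $\Ga_0\subset C_\nu^\times$. The algebra $A_\nu$ is non-zero, because it acts on $k^\Om$. Therefore
$$R=A_\nu\otimes M_6(L\otimes C_\nu)$$
is absorbing and finitely presented, and we have morphisms $\pi\to Q_\nu\to R^\times$. By lemma~\ref{quad}, $R\times R^\op$ is the quotient of $k[Q_\nu]$ by the relations of that lemma.

Let $J$ be the kernel of $k[\pi]\to R\times R^\op$. Let $J_0$ be the ideal generated by those $I_H^2$, with $H\subset\pm\pi$ finitely generated, that lie in $J$. As $J$ is a finitely generated ideal, it suffices to show that $J_0=J$.

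Lift the matrices $x_{ij}(1)$ to elements $y_{ij}\in\pi$, and let $y$ be a word in these lifting $-\mathrm{Id}$. Taking $H=\langle-y\rangle$ gives $(1+y)^2\in J_0$. So $1-y$ is invertible modulo $J_0$, and the elements $y_{ij}-1$ generate the unit right ideal of $k[\pi]/J_0$.

Suppose that $h\in\pm\pi$ and $h-1\in J$. Taking $H=\langle h,y_{ij}\rangle$ gives $(h-1)(y_{ij}-1)\in J_0$ for all $i\neq j$. Hence $h-1\in J_0$. Thus $k[\pi]/J_0$ is a quotient of $k[Q_\nu]$ in which $[-\mathrm{Id}]=-1$. The remaining relations of lemma~\ref{quad} hold as well: take $H$ generated by lifts of $x_{ij}(a)$ and $x_{lm}(b)$. So $J_0=J$. \qed

\section{A quotient of a punctured surface group}\label{s:lasso}

Consider a compact connected oriented surface with finitely many marked points and an interior base point $*$. A \emph{lasso} is an element of the fundamental group of the punctured surface which is conjugate to a small positive loop around a marked point. Conjugations are induced by pushing $*$, so every lasso can be represented with an embedded tail. Lassos are \emph{disjoint} if they go around distinct points and have embedded tails meeting only at $*$.

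\begin{lemma}\label{chain}
If there are at least three marked points, any two lassos are joined by a sequence of lassos in which consecutive terms are disjoint.
\end{lemma}

\begin{proof}
The braid group of the marked points in the complement of $*$ acts transitively on lassos. Fix disjoint lassos $x_1,\dots,x_m$, one for each point. The braid group is generated by the standard half twists and by pushes of the last point along loops avoiding the tail of $x_1$ or that of $x_2$. Each generator fixes some $x_i$. So it preserves the set of lassos that can be joined to the $x_i$.
\end{proof}

Now let $\Si$ be closed, let $D'$ be a set of $m\geq8$ points with $m$ even, and let $\Pi=\pi_1(\Si\sm D',*)$. The products of two lassos generate the kernel of a surjection $\Pi\to\pm\pi_1(\Si)$ which sends each lasso to $-1$. Let $\cP$ be the quotient of $\Pi$ by the relations
\begin{equation}\label{rel}
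x^2=(xx')^3=(xx'x'')^2=1\qquad(x,x',x''\text{ disjoint lassos}).
\end{equation}
Let $\cU$ be the kernel of $\cP\to\pm\pi_1(\Si)$.

\begin{prop}\label{heis}
The group $\cU$ is nilpotent of class at most $2$. The groups $\cU^\ab$ and $[\cU,\cU]$ are killed by $3$. Every lasso acts by $-1$ on the first and trivially on the second.
\end{prop}

\begin{proof}
For a disc or an arc $E$ avoiding $*$, let $\cP_E$ be the image of $\pi_1(\Si\sm(D'\cup E))$. For an arc $\beta$ joining two marked points, let $K_\beta$ be the normal closure in $\cP_\beta$ of a loop $y$ around $\beta$. By lemma~\ref{chain}, the groups $K_\beta$ generate $\cU$.

\emph{Step 1: $K_\beta$ is abelian, the lassos of $\Si\sm\beta$ act on it by $-1$, and $\cU\cap\cP_\beta$ centralizes it.}

Let $x,x'$ be disjoint lassos of $\Si\sm\beta$. Represent them inside $t\cup E$, where $E$ is a disc containing their two marked points and $t$ is an arc from $*$ to $E$. Collapse $\beta$ to a point $v$, remove $E$ and the remaining marked points, and call the resulting surface $S$. Choose $y$ with an embedded tail disjoint from $t\cup E$.

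Let $K'$ be the kernel of the map from the pure braid group of $\{*,v\}$ in $S$ to $\pi_1(S)\times\pi_1(S)$. It is the normal closure of $y$ in $\pi_1(S\sm v,*)$. By symmetry it is also the normal closure of $y$ in $\pi_1(S\sm*,v)$. The latter group is generated by $y$ and $\pi_1(S\sm t,v)$. So $K'$ is generated by the images of $y$ under pushes of $v$ that avoid $t$.

Each of these images has an embedded tail disjoint from $t\cup E$. It is therefore a product $x_1x_2$ such that both $x,x_1,x_2$ and $x',x_1,x_2$ are disjoint triples. By \eqref{rel}, it is inverted by $x$ and by $x'$. Now $\cP_\beta$ is generated by $x$ and $\pi_1(S\sm v,*)$. So the image of $K'$ is normal in $\cP_\beta$ and equals $K_\beta$. Thus $x$ and $x'$ act in the same way on $K_\beta$.

By lemma~\ref{chain}, all lassos of $\Si\sm\beta$ act in the same way. In particular $(yxy^{-1})x^{-1}=y^2$ centralizes $K_\beta$. As $y^3=1$, so do $y$ and its conjugates in $\cP_\beta$. The claims follow.

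\emph{Step 2: if the arcs $\beta_1,\beta_2$ meet exactly in one endpoint, then $[K_{\beta_1},K_{\beta_2}]$ is central in $\cU$.}

Extend the arcs to a chain $\beta_1,\dots,\beta_5$ and write $K_i=K_{\beta_i}$. Let $E$ be a thin disc around $\beta_1\cup\beta_2\cup\beta_3$. Its boundary is a product $y_1y_3$ of loops around $\beta_1$ and $\beta_3$. The group $\cP_E$ maps onto $\pm\pi_1(\Si)$. So by step 1, $K_i$ is generated by the elements $gy_ig^{-1}$, $g\in\cP_E$, for $i=1,3$.

Again by step 1, $K_1$ and $K_3$ commute, and $gy_1y_3g^{-1}$ centralizes $K_2$. So each element of $K_1$ agrees with an element of $K_3$ modulo the centralizer of $K_2$, and conversely. Hence $[K_1,K_2]=[K_2,K_3]$. Repeating the argument, $[K_1,K_2]=[K_4,K_5]$. Call this group $\mathcal C$.

Let $E'$ and $E''$ be disjoint discs around $\beta_1\cup\beta_2$ and $\beta_4\cup\beta_5$. The groups $\cP_{E'}$ and $\cP_{E''}$ generate $\cP$. Both normalize $\mathcal C$, and both act on it through $\pm\pi_1(\Si)$. So a lasso avoiding $E'\cup E''$ induces an automorphism $\iota$ of $\mathcal C$ which commutes with the action of $\cP$. Every lasso is conjugate to one avoiding $E'$ or $E''$, hence also induces $\iota$. Therefore $\cU$ centralizes $\mathcal C$.

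\emph{Step 3.} Work modulo the centre of $\cU$. The group $\cP$ is generated by $\cP_{\beta_1}$ and a loop $y_2$ around $\beta_2$, and $y_2$ now centralizes $K_1$. So $K_1$ is normal. Since $y_2$ and $y_1$ centralize it, the lassos around the endpoints of $\beta_1$ also act on it by $-1$. Thus all lassos do, and $\cU$ centralizes $K_1$. As $\beta_1$ was arbitrary, $\cU$ has class at most $2$.

All lassos act in the same way on $\cU^\ab$. This group is generated by products $xx'$ of disjoint lassos, which are killed by $3$ and inverted by $x$. The statements about $[\cU,\cU]$ follow from the bilinearity of the commutator.
\end{proof}

\section{Meridians and pencils}\label{s:pencil}

\subsection{Filling in meridians}
Let $U$ be a smooth connected quasi-projective variety. Consider a holomorphic map from a punctured disc to $U$ which extends to a map from the disc to a projective compactification. Any element of the corresponding conjugacy class in $\pi_1(U)$ is called a \emph{meridian}.

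\begin{lemma}\label{fill}
Let $\phi:\pi_1(U)\to G$ send every meridian to an element of finite order. Let $N$ be the subgroup generated by the meridians lying in $\ker\phi$. Then $W=\pi_1(U)/N$ is the fundamental group of a smooth projective surface.
\end{lemma}

\begin{proof}
Let $\bar U$ be a smooth projective compactification with normal crossing boundary. The local fundamental groups at the boundary are abelian and generated by meridians, so they have finite image in $W$. The $W$-covering $U'\to U$ therefore extends to a normal analytic space with a proper action of $W$ and quotient $\bar U$. Let $X$ be its functorial resolution \cite{bm}.

The group $\pi_1(U')=N$ maps onto $\pi_1(X)$. Its generators are represented by punctured discs which lift to $U'$ and extend to discs in $X$. So $X$ is simply connected.

To obtain a free action we use a projective bundle, as in \cite{hw}. Let $X'$ be the bundle of lines in $(T_X\oplus\mathcal O_X)^{\oplus3}$. A non-trivial element fixing a point of $X$ acts non-trivially on its tangent space. So $W$ acts freely on $X'$ outside a subset of codimension $\ge3$.

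The resolution involves finitely many blow-ups with invariant centres, and the stabilizers have bounded order. Hence a power of an equivariant relatively ample bundle descends to $X'/W$, which is therefore projective. Its free locus is smooth, with fundamental group $W$. A general linear section of dimension $2$ lies in this locus and is smooth. It has the same fundamental group by the quasi-projective Lefschetz theorem \cite[theor.~1.1.3]{hl}.
\end{proof}

\subsection{A pencil with a prescribed degeneration}

\begin{lemma}\label{pencil}
Let $H_1,\dots,H_r\subset\pm\pi$ be curve subgroups and let $n\geq1$. There are a smooth projective surface $Y'$ with fundamental group $\pi$ and a pencil $(C_t)_{t\in\proj^1}$ on $Y'$, of genus $\geq 2$ and with $n+1$ distinguished base points, such that:
\begin{itemize}
\item[(a)] The curves $C_t$, $t\in\CC$, form a Lefschetz fibration and are smooth at the base points. For a smooth member $\Si$, the group $\pi$ is the quotient of $\pi_1(\Si)$ by the vanishing cycles.
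\item[(b)] For each $j$ there are local coordinates at a point of $C_\infty$ in which $1/t=u^av^b$, with $a,b$ positive and coprime. For large $t$, the core of the annulus $u^av^b=1/t$ bounds a subsurface $S_j\subset C_t$ containing no distinguished point. There is a character $\epsilon_j$ of $\pi_1(S_j)$ for which $\pi_1(S_j)\to\pm\pi$ has image conjugate to $H_j$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $Z_j\to Y$ be the curves defining the $H_j$. Embed their disjoint union $Z$ in $Y\times\proj^N$ over $Y$, with $N\geq3$. A nodal curve in a smooth projective variety of dimension $\ge3$ lies in a smooth ample hypersurface \cite[theor.~7]{ak}. By the Lefschetz theorem, $Z$ thus lies in a smooth surface with fundamental group $\pi$.

On this surface choose a smooth very ample curve $A$, transverse to $Z$, with $A-Z$ ample. Let $Y'$ be the blow-up at $A\cap Z$. The strict transform $A'$ is disjoint from that of $Z$, which we still call $Z$. For each $j$ choose one exceptional curve $E_j$ joining $Z_j$ to $A'$.

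Since $A-Z$ is ample, $A'^2>0$ and $A'$ meets every irreducible curve not contained in $Z$. Order the components of $A'\cup\bigcup E_j\cup Z$, starting with $A'$, so that each later one meets an earlier one. With rapidly decreasing positive multiplicities they form a divisor $\Delta_0$ which is positive on each of them. By Nakai's criterion $\Delta_0$ is ample.

Let $l$ be large and divisible by all these multiplicities. Then $\Delta=l\Delta_0+\sum E_j$ is very ample, and its two multiplicities at each point $Z_j\cap E_j$ are coprime. Let $s_\Delta$ be the section defining $\Delta$, let $s$ be a general section of the same bundle, and put $C_t=\{s=ts_\Delta\}$. For large $l$ the genus is at least $2$, and we can choose $n+1$ base points on $A'$.

(a) The function $t=s/s_\Delta$ is a general linear function on the affine surface $Y'\sm\Delta$. So it has non-degenerate critical points with distinct values. At the base points, each $C_t$ with $t\in\CC$ is smooth and transverse to $\Delta_{\mathrm{red}}$, since all multiplicities of $\Delta$ exceed $1$. The total space over $\CC$ is thus a Lefschetz fibration. Its fundamental group is $\pi_1(\Si)$ modulo the vanishing cycles.

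This total space is obtained from $Y'\sm\Delta$ by adding one section for each base point. That kills a loop around every component of $\Delta$. So the group is also $\pi_1(Y')=\pi$.

(b) Use the point $Z_j\cap E_j$. It is the only point where $Z_j$ meets the rest of $\Delta$. So the annulus there cuts off the part $S_j$ of $C_t$ lying near $Z_j$. This part is connected, as it has a single boundary curve.

It suffices to show that $\pi_1(S_j)\to\pi_1(Z_j)$ is onto, for then we can pull back the given character. Resolving the pencil attaches trees of rational curves to $Z_j$. Let $T$ be a regular neighbourhood of the resulting curve, so that $\pi_1(T)=\pi_1(Z_j)$. The complement $T^*$ of the fibre at infinity fibres over a punctured disc with fibre $S_j$, and $\pi_1(T^*)\to\pi_1(T)$ is onto. As $a$ and $b$ are coprime, $\pi_1(T^*)$ is generated by $\pi_1(S_j)$ and the loops around $u=0$ and $v=0$. These two loops are trivial in $T$.
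\end{proof}

\section{Monodromy: proof of theorem~\ref{real}}\label{s:mono}

\subsection{The representation}
Apply lemma~\ref{pencil} with $n=20$. Let $\Si$ be a smooth member, $p$ one of the distinguished points, and $D$ the set of the $n$ others, which we call marked points. Curves, discs and arcs in $\Si$ avoid $p$ unless we say otherwise. An arc joins two marked points, and an $m$-disc is a disc containing exactly $m$ of them.

Let $U_0$ be the variety of pairs consisting of a smooth $C_t$, $t\in\CC$, and an $n$-element subset of $C_t\sm p$. There is an exact sequence
$$1\to B\to\pi_1(U_0)\to F\to1.$$
Here $B$ is the braid group of $n$ points in $\Si\sm p$, and $F$ is freely generated by loops around the critical values. By the Birman exact sequence, an element of $\pi_1(U_0)$ is an element of $F$ together with a mapping class of $(\Si,p,D)$ lifting its monodromy.

Fix a character $\chi:\pi_1(\Si\sm D,p)\to\{\pm1\}$ equal to $-1$ around each marked point. Pushing one point along a loop multiplies $\chi$ by the class dual to that loop. So $B$ permutes these characters transitively. Let $U\to U_0$ be the finite covering defined by the stabilizer of $\chi$, and let $B_\chi=B\cap\pi_1(U)$.

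For a quotient $\Theta$ of $k[\pi_1\Si]$ as an algebra with involution, put
$$M(\Theta)=H_1(\Si\sm D;\Theta),$$
where a loop $\gamma$ acts on $\Theta$ by right multiplication by $\chi(\gamma)\gamma$. Loops around marked points act by $-1$, and $2$ is invertible. So $M(\Theta)$ is a free left $\Theta$-module of finite rank, compatible with change of $\Theta$. For the same reason, Poincar\'e duality gives a unimodular skew-Hermitian form $\langle\,,\rangle$ on it, linear in the first variable.

We recall the Picard--Lefschetz formulas. A simple closed curve $c$ with monodromy $1$ carries a class, defined up to $\pm\pi_1(\Si)$. The Dehn twist $T_c$ acts by the transvection
$$t_c(x)=x+\langle x,c\rangle c,\qquad t_c^3=1.$$
If $c$ has monodromy $-1$, then $T_c^2$ acts trivially. The class of an arc $e$ is that of the curve surrounding it. The half twist $\sigma_e$ acts by $x\mapsto x+\frac12\langle x,e\rangle e$, which is $t_e^{-1}$.

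The group $\pi_1(U)$ preserves the map $\pi_1(\Si\sm D,p)\to\pm\pi$. We get a morphism
$$\phi:\pi_1(U)\longrightarrow G,$$
where $G$ is the unitary group of $M=M(\La)$. The summands $\eps M$ and $\bar\eps M$ are isotropic and dual to each other. Hence $G=GL(\eps M)\simeq R^\times$.

By semistable reduction for pointed curves with a map to $Y'$, some power of any meridian is a product of twists along disjoint curves that are null-homotopic in $Y'$. These curves have monodromy $\pm1$. So $\phi$ sends meridians to elements of finite order. Let $W$ be the projective group given by lemma~\ref{fill}; we still write $\phi:W\to G$.

Let $B^0\subset B_\chi$ be the normal subgroup generated by the half twists, and let $W^0$ be its image in $W$. We shall show that $W^0$ has finite index in $W$ and that $\phi:W^0\to G$ is an isomorphism. This proves theorem~\ref{real}.

\subsection{Relations in $W$}
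Call $S\subset\Si\sm(D\cup p)$ a \emph{subsurface of type $j$} if it is isotopic to $S_j$ in $\Si\sm p$ and $\chi|_S=\epsilon_j$. Such subsurfaces exist, since $B$ is transitive on characters. They can be taken away from any given $3$-disc, since $B_\chi$ is transitive on $3$-discs.

The curve $\delta=\partial S$ has trivial monodromy in $\pm\pi$. The Mayer--Vietoris sequence
$$M(k[\pi])\to H_0(\delta;k[\pi])\to H_0(S;k[\pi])\oplus0$$
shows that the elements $\langle x,\delta\rangle$ form the left ideal $k[\pi]I_H$, for a conjugate $H$ of $H_j$. Therefore
\begin{equation}\label{ideal}
\text{the products }\langle x,\delta\rangle\langle\delta,y\rangle,\ \ x,y\in M(k[\pi]),\ \text{ span the ideal }(I_{H_j}^2).
\end{equation}

\begin{lemma}\label{relations}
The following relations hold in $W$.
\begin{itemize}
\item[(a)] Half twists satisfy $\sigma^3=1$. If $c$ bounds a disc, then $T_c^3=1$ when $\chi(c)=1$, and $T_c^2=1$ when $\chi(c)=-1$.
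\item[(b)] The same holds for a curve $c$ isotopic in $\Si\sm p$ to a vanishing cycle, where $T_c$ is paired with the corresponding generator of $F$.
\item[(c)] If $d$ bounds a $2$-disc and $d'$ is obtained by enlarging this disc across $p$, then $T_{d'}=T_d$.
\item[(d)] Let $\delta$ bound a subsurface of type $j$, and let $\delta'$ be obtained by enlarging the subsurface across one marked point. Then $\tau=T_{\delta'}^2T_\delta^{-2}$ is trivial.
\end{itemize}
\end{lemma}

\begin{proof}
The powers in (a) and (b) lie in $\ker\phi$, so it suffices to see that they are meridians. In (a), let the points of the disc collide. In (b), the marked points lie outside the vanishing annulus, and we continue them as holomorphic sections near the singular fibre.

For (c), take a coordinate $z$ centred at $p$. The pair of points $\{z+z^3,z-z^3\}$ defines the meridian $T_{d'}T_d^2$. Its image under $\phi$ is $t_d^3=1$. So it is trivial in $W$, and (a) gives $T_{d'}=T_d$.

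In (d), $\tau$ acts on $M(k[\pi])$ by $t_\delta$. By \eqref{ideal} and unimodularity, $\phi(\tau)=1$. In the coordinates of lemma~\ref{pencil}(b), place one marked point at $(u,v)$ and leave the others at distinguished points. This maps a product of two punctured discs to $U_0$, and gives a morphism $\ZZ^2\to\pi_1(U_0)$. Vectors with positive entries are meridians. The vector $(b,-a)$ pushes the point once around the annulus.

After conjugating this morphism, $\tau$ is thus the image of $\pm2(b,-a)$. Choose a large $l$ such that $(l,l)$ maps into $\ker\phi$. Then $(l,l)$ and $(l,l)\pm2(b,-a)$ are meridians in $\ker\phi$, and $\tau$ is their quotient.
\end{proof}

Moving a curve across a marked point changes the sign of $\chi$ on it. So by (b), both the square and the cube of each generator of $F$ have lifts that are trivial in $W$. Hence $B_\chi\to W$ is onto, and $W/W^0$ is a quotient of
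$$B_\chi/B^0=2H_1(\Si,\ZZ)\subset H_1(\Si,\ZZ)=B/B^0.$$
Again by (b), six times each vanishing cycle is zero in $W/W^0$. The vanishing cycles span $H_1(\Si,\QQ)$, since $b_1(Y)=0$. So $W^0$ has finite index in $W$.

\subsection{Surjectivity}
Let $\cE$ be a family of at most three disjoint $3$-discs. Their boundaries have monodromy $-1$. So $M$ is the orthogonal sum of the rank two modules $M_E=H_1(E\sm D;\La)$, $E\in\cE$, and of the homology $M^\cE$ of the complement, which is free. Let $G^\cE\subset G$ be the unitary group of $M^\cE$. Let $W^\cE\subset W^0$ be generated by the half twists along arcs avoiding the discs.

\begin{lemma}\label{onto}
If $\cE$ has at most two members, then $\phi(W^\cE)=G^\cE$.
\end{lemma}

\begin{proof}
We first check, for up to three discs, that $M^\cE$ is spanned by the classes of arcs avoiding the discs. Regard the discs as extra marked points. Then $M^\cE$ is spanned by the classes $[xx']$ of products of two lassos, and $[xx']+[x'x'']=[xx'']$. If $x_0$ goes around a disc and $x$ around an ordinary point, then $2[x_0x]=[(x_0xx_0^{-1})x]$. So lassos around ordinary points suffice, and lemma~\ref{chain} applies.

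Now add a further disc $E$, so that $M^\cE=M_E\oplus M^{\cE\cup E}$. Let $u$ be the class of an arc in $E$, and $v$ that of an arc avoiding all the discs. Let $g\in\pi_1(\Si)$. We can join the two arcs by an embedded path in any homotopy class in $\Si$, by pushing the second arc along it. So there is a $4$-disc avoiding $\cE$ whose boundary has class $u\pm gv$ for one of the two signs. Its boundary twist lies in $W^\cE$. Hence $\phi(W^\cE)$ contains $t_{u\pm gv}t_u^{-1}t_v^{-1}=\eta(\pm g)$, where
$$\eta(r):x\longmapsto x+\langle x,u\rangle rv+\langle x,v\rangle\bar ru.$$
As $\eta$ is additive, $\phi(W^\cE)$ contains $\eta(r)$ for all $r\in\La$.

On $\eps M$, the last term vanishes for $r\in\eps\La$, and the middle term vanishes for $r\in\bar\eps\La$. Letting $u$ and $v$ vary, we obtain both block unipotent subgroups of $GL(\eps M_E\oplus\eps M^{\cE\cup E})$. They generate the elementary group, which is $G^\cE$ by proposition~\ref{units}(c).
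\end{proof}

Choose a disc containing all the marked points, with standard generators $\sigma_1,\dots,\sigma_{n-1}$. Let $E$ be the $3$-disc around the first three points; every $3$-disc arises in this way. Then
\begin{equation}\label{gen}
W^0=\langle\sigma_1,\sigma_2,\sigma_3,W^E\rangle.
\end{equation}
Indeed, $B$ is generated by the $\sigma_i$ and by pushes of the last point avoiding a disc around the first four. So the subgroup of $B$ generated by $\sigma_1,\sigma_2,\sigma_3$ and the half twists avoiding $E$ is normal. It is therefore $B^0$.

\subsection{Centrality}

\begin{prop}\label{central}
The group $W^E\cap\ker\phi$ is central in $W^0$.
\end{prop}

\begin{proof}
Collapse the arc of $\sigma_1$ to a point $*$, and let $D'$ be the set of the other $n-2$ marked points. Pushing the pair along loops gives a morphism
$$P:\pi_1(\Si\sm(D'\cup p),*)\longrightarrow Z_W(\sigma_1)/\langle\sigma_1\rangle,$$
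where $Z_W$ denotes the centralizer. It sends a simple loop to $T_cT_{c'}^{-1}$, where $c$ and $c'$ are the two sides of the loop. It is equivariant under the group $B'\subset B_\chi$ of braids that leave the pair alone.

By lemma~\ref{relations}(c), $P$ factors through $\Pi=\pi_1(\Si\sm D',*)$. By lemma~\ref{relations}(a), it kills the relations \eqref{rel}. So $\cV=P(\cU)$ has the properties listed in proposition~\ref{heis}.

Let $M'(\Theta)=H_1(\Si\sm D';\Theta)$. The module $M'(k[\pi_1\Si])$ is the largest quotient of the abelianized kernel of $\Pi\to\pm\pi_1(\Si)$ which is killed by $3$ and on which lassos act by $-1$. Hence
$$\cV^\ab=M'(k[\pi_1\Si])/\cK$$
for a submodule $\cK$ stable under $B'$. We claim that $\cV^\ab$ is a quotient of $M'(\La)$.

Consider the classes $v=[xx']$ of pairs of disjoint lassos. They span $M'$, and they form a set stable under $\pm\pi_1(\Si)$. Up to sign they form one $B'$-orbit: a braid carries any pair to any other, and pushing a third point restores $\chi$. So
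$$J=\{r\in k[\pi_1\Si]:rv\in\cK\}$$
does not depend on $v$. It is a two-sided ideal, and $JM'\subset\cK$. For $h\in\cK$, the half twist along the arc of $v$ gives $\langle h,v\rangle v\in\cK$. Hence $\langle\cK,M'\rangle\subset J$.

Let $c$ be a vanishing cycle, isotoped to pass through $*$. We can give it either sign $\chi(c)$ without changing its class in $\pi_1(\Si)$. By lemma~\ref{relations}(b), $P(c)^3=1$ in one case and $P(c)^2=1$ in the other. Conjugation by $P(c)$ acts on $\cV^\ab$ as multiplication by $\chi(c)c$. So $J$ contains $c^3-1$ and $c^2-1$, hence $c-1$. By lemma~\ref{pencil}(a), we may replace $k[\pi_1\Si]$ by $k[\pi]$.

Next take $\tau\in B'$ as in lemma~\ref{relations}(d). It is trivial in $W$, so it acts trivially on $\cV^\ab$. Thus $\langle x,\delta\rangle\delta\in\cK$ for all $x\in M'(k[\pi])$, and $\langle x,\delta\rangle\langle\delta,y\rangle\in J$ for all $x,y$. By \eqref{ideal}, which holds equally for $M'$, we get $I_{H_j}^2\subset J$. This proves the claim.

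Now let $b\in W^E\cap\ker\phi$. The module $M'(\La)$ is identified with $M^E$, compatibly with half twists. So $b$ acts trivially on $\cV^\ab$. It also fixes the lasso $x_0$ inside $E$ around the third point.

For any lasso $x$ we have $P(xx_0)\in\cV$. Hence $bP(x)b^{-1}=P(x)z$ for some $z\in[\cV,\cV]$. The element $z$ commutes with $P(x)$, so squaring gives $z^2=1$. As $z^3=1$, we get $z=1$.

Thus $b$ commutes with the push of the pair along any product of lassos, up to a power of $\sigma_1$. That power is trivial, because $\phi(b)=1$ and $\phi$ is injective on $\langle\sigma_1\rangle$.

Consider a $4$-disc containing $E$, with generators $\sigma_1,\sigma_2,\sigma$ and boundary twist $T$. Let $\mathcal B$ be the image of its braid group in $W$. The push of the first two points around the last two is $T\sigma^{-2}=T\sigma$, up to a power of $\sigma_1$. So the centralizer of $b$ in $\mathcal B$ contains $\sigma_1$, $\sigma_2$ and $T\sigma$. Together with the central element $T$ it generates $\mathcal B$. It is therefore normal, and contains the conjugate $\sigma$ of $\sigma_1$.

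Finally, let $\beta$ be an arc avoiding $E$. Join the third point to one end of $\beta$ by an arc $\alpha$ that extends $E$ to a $4$-disc. Then $\sigma_\beta$ lies in the group generated by the half twists along $\alpha$ and $\sigma_\beta(\alpha)$. Both commute with $b$ by the previous paragraph. By \eqref{gen}, $b$ is central in $W^0$.
\end{proof}

\subsection{End of the proof}
The image in $W$ of the braid group of a $5$-disc is perfect. Indeed, the relations $\sigma^3=1$ and $T_c^2=1$, where $c$ is the boundary, have exponent sums $3$ and $40$. Such subgroups generate $W^E$, so $W^E$ is perfect.

By lemma~\ref{onto} and proposition~\ref{central}, $W^E$ is thus a perfect central extension of $G^E\simeq R^\times$. Since $H_2(R^\times,\ZZ)=0$, the map $\phi:W^E\to G^E$ is an isomorphism.

Let $E_1,E_2,E_3$ be the discs around the first three consecutive triples of points, and let $s_i:G^{E_i}\to W^{E_i}$ be the inverse isomorphisms. By lemma~\ref{onto},
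$$G^{E_i}\cap G^{E_j}=\phi(W^{\{E_i,E_j\}}),$$
so $s_i$ and $s_j$ agree on this intersection. By proposition~\ref{units}(b), the $s_i$ extend to a section $s:G\to W^0$ of $\phi$. Its image contains $W^{E_1}$ and $W^{E_3}$, and the latter contains $\sigma_1,\sigma_2,\sigma_3$. So $s$ is onto by \eqref{gen}, and $W^0\simeq G\simeq R^\times$. \qed

\section{Proof of theorem~\ref{main}}\label{s:end}

Let $\pi\subset PU(2,1)$ be the Deligne--Mostow lattice with weights $(\frac25,\frac25,\frac25,\frac25,\frac25)$ \cite{dm}. It acts cocompactly on the ball $\mathbf B^2$, so it is hyperbolic. It is generated by complex reflections of order $5$, so $b_1(\pi)=0$. It is an arithmetic group attached to a Hermitian form over $\QQ(\zeta_5)$.

Call a point or a complex geodesic of $\mathbf B^2$ \emph{rational} if it is defined over this field. Rational points are dense, and any two of them lie on a rational complex geodesic. By arithmeticity, the stabilizer in $\pi$ of a rational complex geodesic acts cocompactly on it.

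Let $\pi_0\lhd\pi$ be torsion-free of finite index. Let $V$ be a simply connected smooth projective variety with a free action of $\pi/\pi_0$ \cite{se}. Then $Y=(\mathbf B^2\times V)/\pi$ is smooth and projective, with fundamental group $\pi$.

\subsection{A hyperbolic quotient}
Fix a rational point $o$ with trivial stabilizer, and a finite symmetric set of non-trivial generators $s$ of $\pi$. Let $\ell_s$ be the complex geodesic through $o$ and $so$. Let $E_1,\dots,E_m$ be the stabilizers of representatives of the $\pi$-orbits of the $\ell_s$. These orbits are locally finite, so there is a rational complex geodesic in none of them. Let $E_0$ be its stabilizer.

The $E_i$ are quasi-convex. They form an almost malnormal family, because two distinct complex geodesics share at most one point at infinity. They are also residually finite. So we can apply Dehn filling with $N_0=1$ and with $N_i$ of finite index in $E_i$ for $i\geq1$.

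The quotient $Q=\pi/K$ is hyperbolic. It contains $E_0$, so it is non-elementary. The group $K$ contains a finite index subgroup of the stabilizer of every translate of every $\ell_s$.

\begin{lemma}\label{curves}
For every finitely generated subgroup $H\subset\pm\pi$ there is a curve subgroup $H'$ with $H\subset H'\subset HK$.
\end{lemma}

\begin{proof}
Fix $v\in V$, and take the image of $(o,v)$ as base point of $Y$. Let $\pm h$ be a generator of $H$, and write $h=s_1\cdots s_l$. The geodesics $s_1\cdots s_{i-1}\ell_{s_i}$ form a chain from $o$ to $ho$.

Divide each geodesic $\ell$ of the chain by a finite index subgroup of its stabilizer which lies in $K\cap\pi_0$ and does not identify its entry and exit points. The quotient is a smooth projective curve, and it maps to $Y$ through $\ell\times\{v\}$. If $hv\neq v$, add a smooth connected curve in $\{ho\}\times V$ through $(ho,v)$ and $(ho,hv)$. Gluing these curves gives a chain mapping to $Y$. The fundamental groups of its components map into $K$, and a path from one end to the other maps to $h$.

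Do this for each generator of $H$. Attach both ends of every chain to distinct points of one copy of $\proj^1$, which is mapped to the base point. For $h=1$ use a contracted $\proj^1$ as the chain. The fundamental group of the resulting curve is the free product of the groups of the components and a free group with one generator for each chain. Let $\epsilon$ be trivial on the former and take the prescribed signs on the latter.
\end{proof}

\subsection{Conclusion}
Apply theorem~\ref{quot} to $\pi\to Q$ and to the given finitely presented group $\Ga_0$. We obtain an absorbing algebra $R$ with $\Ga_0\subset R^\times$, and an isomorphism
$$k[\pi]/(I_{H_1}^2,\dots,I_{H_r}^2)\simeq R\times R^\op$$
under which the involution exchanges the two factors. The group $K$ maps to $1$ in this algebra. So the ideal does not change when we replace each $H_j$ by the curve subgroup $H_j'$ of lemma~\ref{curves}.

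By theorem~\ref{real}, $\Ga=R^\times$ is the fundamental group of a smooth projective surface. By theorem~\ref{acyclic}, it is infinite, acyclic and without proper subgroups of finite index. \qed

\begin{thebibliography}{99}
\bibitem{aas} G.~Abrams, P.~Ara, M.~Siles Molina, \emph{Leavitt path algebras}, Lecture Notes in Math.\ 2191, Springer (2017).
\bibitem{abckt} J.~Amor\'os, M.~Burger, K.~Corlette, D.~Kotschick, D.~Toledo, \emph{Fundamental groups of compact K\"ahler manifolds}, AMS (1996).
\bibitem{af} J.~Aramayona, L.~Funar, Quotients of the mapping class group by power subgroups, arXiv:1804.10440.
\bibitem{as} J.~Assion, Einige endliche Faktorgruppen der Zopfgruppen, Math.\ Z.\ 163 (1978).
\bibitem{bdm} G.~Baumslag, E.~Dyer, C.~F.~Miller III, On the integral homology of finitely presented groups, Topology 22 (1983).
\bibitem{bm} E.~Bierstone, P.~Milman, Canonical desingularization in characteristic zero by blowing up the maximum strata of a local invariant, Invent.\ Math.\ 128 (1997).
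\bibitem{bk} F.~Bogomolov, L.~Katzarkov, Complex projective surfaces and infinite groups, Geom.\ Funct.\ Anal.\ 8 (1998).
\bibitem{bo} B.~Bowditch, Relatively hyperbolic groups, Internat.\ J.\ Algebra Comput.\ 22 (2012).
\bibitem{bh} M.~Bridson, A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Springer (1999).
\bibitem{cios} I.~Chifan, A.~Ioana, D.~Osin, B.~Sun, Wreath-like products of groups and their von Neumann algebras I, Ann.\ of Math.\ 198 (2023).
\bibitem{dgo} F.~Dahmani, V.~Guirardel, D.~Osin, Hyperbolically embedded subgroups and rotating families in groups acting on hyperbolic spaces, Mem.\ AMS 245 (2017).
\bibitem{dm} P.~Deligne, G.~D.~Mostow, Monodromy of hypergeometric functions and non-lattice integral monodromy, Publ.\ Math.\ IH\'ES 63 (1986).
\bibitem{ej} M.~Ershov, A.~Jaikin-Zapirain, Property (T) for noncommutative universal lattices, Invent.\ Math.\ 179 (2010).
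\bibitem{ef} P.~Eyssidieux, L.~Funar, Orbifold K\"ahler groups related to mapping class groups, arXiv:2112.06726.
\bibitem{hl} H.~Hamm, L\^e D.~T., Lefschetz theorems on quasi-projective varieties, Bull.\ Soc.\ Math.\ France 113 (1985).
\bibitem{hw} W.~Hu, P.~Wu, Projective surfaces with infinite fundamental group and trivial profinite completion, arXiv:2611.17847.
\bibitem{kh} H.~V.~Khanh, General linear and Steinberg groups over the Leavitt algebra $L_{\mathbb F_2}(1,2)$, arXiv:2609.08428.
\bibitem{ak} S.~Kleiman, A.~Altman, Bertini theorems for hypersurface sections containing a subscheme, Comm.\ Algebra 7 (1979).
\bibitem{kl} B.~Klingler, On the cohomology of K\"ahler groups, arXiv preprint (2010).
\bibitem{kkm} B.~Klingler, V.~Koziarz, J.~Maubon, On the second cohomology of K\"ahler groups, Geom.\ Funct.\ Anal.\ 21 (2011).
\bibitem{ko} J.~Koll\'ar, \emph{Shafarevich maps and automorphic forms}, Princeton Univ.\ Press (1995).
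\bibitem{ol} A.~Yu.~Olshanskii, On residualing homomorphisms and $G$-subgroups of hyperbolic groups, Internat.\ J.\ Algebra Comput.\ 3 (1993).
\bibitem{os} D.~Osin, Peripheral fillings of relatively hyperbolic groups, Invent.\ Math.\ 167 (2007).
\bibitem{re} A.~Reznikov, The structure of K\"ahler groups I: second cohomology, in \emph{Motives, polylogarithms and Hodge theory}, Int.\ Press (2002).
\bibitem{se} J.-P.~Serre, Sur la topologie des vari\'et\'es alg\'ebriques en caract\'eristique $p$, Symposium internacional de topolog\'ia algebraica, Mexico (1958).
\bibitem{su} B.~Sun, Cohomology of group theoretic Dehn fillings I: Cohen--Lyndon type theorems, J.\ Algebra 542 (2020).
\bibitem{sw} M.~Szymik, N.~Wahl, The homology of the Higman--Thompson groups, Invent.\ Math.\ 216 (2019).
\bibitem{wa} J.~Wagoner, Delooping classifying spaces in algebraic $K$-theory, Topology 11 (1972).
\end{thebibliography}

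\end{document}
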